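\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gl}{GL}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Prescribed holonomy and the formal principle]
{Prescribed holonomy and the formal principle for curves with indefinite normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Abstract}

The formal principle says that a neighborhood of a compact submanifold is determined by its formal completion. For a curve, it is known to hold if the normal bundle is positive or negative. This paper deals with indefinite normal bundles, those with a subbundle of positive degree and a quotient of negative degree.

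We prove that every indefinite bundle on every compact Riemann surface is the normal bundle of a neighborhood that violates the formal principle. To do so, we attach a neighborhood to each irrationally indifferent germ in one variable. Its formal class depends only on the multiplier, whereas its analytic class determines the germ up to conjugacy.

As an application, we list all the Harder--Narasimhan types that guarantee the formal principle. A bundle on the projective line guarantees it if and only if it is ample or its dual is nef.

\section{Introduction}

Let $A$ be a compact Riemann surface and let $N$ be a holomorphic vector bundle on $A$. A \emph{neighborhood} of $A$ is a germ along $A$ of a complex manifold containing $A$. Two neighborhoods are \emph{analytically equivalent} if there is a biholomorphism between them that sends $A$ onto $A$. They are \emph{formally equivalent} if their completions along $A$ are isomorphic. Denote by $\mathcal M(N)$ and $\widehat{\mathcal M}(N)$ the sets of analytic and formal classes of neighborhoods with normal bundle $N$. Completion defines a map
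\begin{equation}\label{map}
\mathcal M(N)\to\widehat{\mathcal M}(N).
\end{equation}
A neighborhood satisfies the \emph{formal principle} if every neighborhood formally equivalent to it is analytically equivalent to it. The problem of deciding which normal bundles guarantee this property, that is, when \eqref{map} is injective, goes back to Nirenberg--Spencer \cite{NS} and Grauert \cite{Gra}.

We call $N$ \emph{indefinite} if it has a subbundle of positive degree and a quotient bundle of negative degree. Our main result settles the problem for all such bundles.

\begin{thm}\label{main}
If $N$ is indefinite, the map \eqref{map} is not injective. In fact, one of its fibers contains a continuum of classes.
\end{thm}

The definite case is classical. Negative bundles were treated by Grauert \cite{Gra} and Hironaka--Rossi \cite{HR}, and positive ones by Griffiths \cite{Gri}, Hirschowitz \cite{Hi} and Commichau--Grauert \cite{CG}. Since an ample bundle on a curve has a positively curved metric \cite{Um}, these works give the following statement.

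\begin{thm}\label{definite}
If $N$ or $N^*$ is ample, the map \eqref{map} is injective.
\end{thm}

The theorems on mixed curvature and partial positivity \cite{Gri,CG,Hal} add nothing to this when the submanifold is a curve. For normal bundles of degree zero there are the counterexamples of Arnold \cite{Ar}, Ueda \cite{Ue} and Loray--Touzet--Voronin \cite{LTV}, and recent projective ones by Filip--Tosatti \cite{FT}. Gong and Stolovitch \cite{GS} linearize neighborhoods under small divisor conditions. Hirschowitz conjectured the formal principle for unobstructed submanifolds with globally generated normal bundle, and Hwang \cite{Hw} proved it for a general deformation of a free rational curve, among other cases; see also \cite{HH}. That approach needs deformations of $A$ that fill a neighborhood, and there are none if $N$ is indefinite. To our knowledge, the indefinite case was open already for $N=\OO(1)\oplus\OO(-1)$ on $\PP$.

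Theorem \ref{main} comes from a realization theorem. Given an irrational $\alpha\in(0,1)$, let $\diff_\alpha$ be the set of germs $h\in\diff(\C,0)$ with $h'(0)=e^{-2\pi i\alpha}$.

\begin{thm}\label{realization}
Let $N$ be indefinite and let $\alpha\in(0,1)$ be irrational. There are neighborhoods $X_h$ of $A$ with normal bundle $N$, indexed by $h\in\diff_\alpha$, such that
\begin{enumerate}
\item all the $X_h$ are formally equivalent;
\item if $X_h$ and $X_{\tilde h}$ are analytically equivalent, then $h$ and $\tilde h$ are analytically conjugate.
\end{enumerate}
\end{thm}

Yoccoz \cite{Yo} proved that $\diff_\alpha$ contains a continuum of analytic conjugacy classes whenever $\alpha$ is not a Brjuno number. So Theorem \ref{realization} implies Theorem \ref{main}. In particular, small divisors obstruct the formal principle even around a simply connected curve.

\begin{defn}
The \emph{type} of a bundle of rank $n$ on $A$ is the list $\mu_1\ge\dots\ge\mu_n$ of the slopes of the quotients of its Harder--Narasimhan filtration, each repeated according to the rank. We call the $\mu_i$ the \emph{slopes} of the bundle.
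\end{defn}

A bundle is indefinite exactly when $\mu_1>0>\mu_n$. Thus Theorem \ref{definite} has the following converse.

\begin{cor}
Suppose that the extreme slopes of $N$ are not zero. Then \eqref{map} is injective if and only if $N$ or $N^*$ is ample.
\end{cor}

After examining the types with a vanishing extreme slope, we obtain the complete list.

\begin{thm}\label{types}
Let $\mu_1\ge\dots\ge\mu_n$ be the type of some bundle on $A$. The formal principle holds for all neighborhoods of $A$ whose normal bundle has this type if and only if
\[
\mu_n>0,\qquad\text{or}\qquad \mu_1<0,\qquad\text{or}\qquad A=\PP\ \text{ and }\ \mu_1=0.
\]
In particular, for $N=\bigoplus\OO(a_i)$ on $\PP$, the map \eqref{map} is injective if and only if all $a_i>0$ or all $a_i\le0$.
\end{thm}

The case $\mu_1>0=\mu_n$ on $\PP$ shows in passing that Hwang's theorem does not extend to every free rational curve, as \cite[Conjecture 1.3]{Hw} would predict. In positive genus, when an extreme slope vanishes, the answer for an individual bundle can depend on more than its type \cite{Ar}. We do not classify those bundles.

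Our method comes from the work of Rib\'on and Rosas \cite{RR}, which extends a theorem of P\'erez-Marco and Yoccoz \cite{PY}. They realize a prescribed holonomy by cutting a model along a real hypersurface and gluing it back by transport along the leaves. A negative spectrum makes the gluing map close to the identity near a divisor, so the new complex structure extends across it. Here, the negative part of $N$ makes room for two of their saddles, with holonomies $h$ and $h^{-1}$. We cut the total space of $N$ and glue it back along the leaves, for a time that depends transcendentally on the positive part of $N$. This turns the holonomy into an invariant of the manifold, and not only of the foliation.

Section \ref{secprelim} collects some facts on bundles and neighborhoods, and Section \ref{secsaddle} provides the foliation. In Section \ref{secmain} we construct $X_h$ and reduce Theorem \ref{realization} to Proposition \ref{rigid}, which is proved in Sections \ref{seclines} and \ref{secrigid}. In Section \ref{secsurgery} we adapt the surgery of \cite{RR} to a limiting case. Theorem \ref{types} is proved in Section \ref{secapp}.

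\section{Properties of bundles and neighborhoods}\label{secprelim}

\subsection{Slopes}
We use the following standard facts about bundles on a curve, see \cite[\S 6.4]{La}.
\begin{itemize}
\item A morphism $B\to B'$ is zero if every slope of $B$ is greater than every slope of $B'$.
\item Duality changes the signs of the slopes. The slopes of tensor products and symmetric powers are sums of slopes of the factors.
\item A bundle is ample if and only if all its slopes are positive.
\end{itemize}
If the largest slope $\mu$ of $B$ is negative, then $h^0(B)=0$. Otherwise, a section vanishing at $\lfloor\mu\rfloor+1$ points is zero, so $h^0(B)\le(\mu+1)\rk B$.

\subsection{Neighborhoods}
All manifolds are germs along the indicated sets, and we shrink them without notice. If $A=A_0\cup A_1$ is an open cover, two germs of manifolds along $A_0$ and $A_1$ can be glued into a neighborhood of $A$ by any germ of biholomorphism along $A_0\cap A_1$ that fixes this set pointwise.

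Let $A\subset E\subset X$ be submanifolds. A map is \emph{formal along $E$} if it is defined on the completion of $X$ along $E$. Locally it is a power series in the equations of $E$, with holomorphic coefficients. An isomorphism that is formal along $E$ and preserves $A$ induces a formal equivalence of neighborhoods of $A$.

The next lemma is classical \cite{An,Har}. We recall its short proof.

\begin{lem}\label{dependence}
Let $X$ be a $d$-dimensional neighborhood of a compact curve $A$ with ample normal bundle $B$. Then any $d+1$ meromorphic functions on $X$ are algebraically dependent.
\end{lem}
\begin{proof}
Write the functions as $s_i/s_0$, where $s_0,\dots,s_{d+1}$ are sections of a line bundle $\mathcal L$. Filtering by the order of vanishing along $A$, we get
\[
h^0(X,\mathcal L^m)\le\sum_{j\ge0}h^0(A,\mathcal L^m\otimes S^jB^*).
\]
Since the slopes of $B$ are positive, only the terms with $j=O(m)$ are nonzero, and each of them is $O(m^{d-1})$. So the sum is $O(m^d)$. The number of monomials of degree $m$ in the $s_i$ grows like $m^{d+1}$, so they are linearly dependent for large $m$.
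\end{proof}

\begin{lem}\label{unique}
Let $A\subset E\subset X$ and $A\subset E'\subset X'$ be submanifolds with $\dim E=\dim E'$. Suppose that $N_{A/E}$ is ample and that $N_{E'/X'}|_A$ has no positive slope. Then every analytic equivalence $\Phi\colon X\to X'$ sends $E$ onto $E'$.
\end{lem}
\begin{proof}
Let $\mathcal I$ be the ideal of $A$ in $E$. Suppose that $\Phi|_E$ pulls the ideal of $E'$ back into $\mathcal I^j$, which is true for $j=1$. Reduction modulo $\mathcal I^{j+1}$ gives a morphism
\[
(\Phi|_A)^*\big(N^*_{E'/X'}|_A\big)\to S^jN^*_{A/E}.
\]
The slopes of the source are nonnegative and those of the target are negative, so the morphism is zero. By induction the pullback lies in every $\mathcal I^j$, and hence it vanishes.
\end{proof}

\section{Construction of a foliation with two saddles}\label{secsaddle}

We need the realization theorem of \cite{RR} in the plane, where it is due to P\'erez-Marco and Yoccoz.

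\begin{thm}[\cite{PY,RR}]\label{saddle}
Let $a<0$ be irrational and let $h\in\diff(\C,0)$ satisfy $h'(0)=e^{2\pi ia}$. There is a germ of holomorphic vector field $\zeta\partial_\zeta+(a+c(\zeta,w))\,w\partial_w$, with $c(0)=0$, whose holonomy along $\{w=0\}$ is analytically conjugate to $h$.
\end{thm}

We join two such saddles along a rational curve, in the manner of Lins Neto \cite{LN}.

\begin{pro}\label{field}
Given $h\in\diff_\alpha$, there is $b\in\C\{u,v\}$ with $b(0)=0$ such that the vector field
\[
Z=\zeta\,\partial_\zeta+\big(b(\zeta w,w)-\alpha\big)\,w\,\partial_w,
\]
defined near $\C\times\{0\}$, has the following property. For every $\zeta_0\in\C^*$, the restriction $h_{\zeta_0}$ of $\exp(2\pi iZ)$ to $\{\zeta=\zeta_0\}$ is analytically conjugate to $h$.
\end{pro}
\begin{proof}
Apply Theorem \ref{saddle} to $h$ with $a=-\alpha$, and to $h^{-1}$ with $a=\alpha-1$. We get vector fields $Z_0$ and $Z_\infty$, in coordinates $(\zeta,w)$ and $(\zeta_\infty,w_\infty)$. After rescaling the first coordinates, they are defined near the disc of radius $2$ in the first axis. Let $\chi\colon\{\zeta=1\}\to\{\zeta_\infty=1\}$ conjugate $\exp(2\pi iZ_0)$ to $\exp(-2\pi iZ_\infty)$. Then
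\[
(\zeta,w)\mapsto\exp(-\log\zeta\;Z_\infty)\circ\chi\circ\exp(-\log\zeta\;Z_0)(\zeta,w)
\]
is single-valued over $1/2<|\zeta|<2$ and sends $Z_0$ to $-Z_\infty$. It has the form $\zeta_\infty=1/\zeta$, $w_\infty=\chi'(0)\zeta w+O(w^2)$. Gluing by this map, we obtain a surface containing a rational curve of self-intersection $-1$. It carries a submersion $\zeta$ onto $\PP$ and a vector field $Z$ with $Z(\zeta)=\zeta$.

This surface is the blow-up of $(\C^2,0)$. The fibers $\zeta=0$ and $\zeta=\infty$ descend to transverse smooth curves, which we take as the axes $\{u=0\}$ and $\{v=0\}$. The function $\zeta v/u$ is a unit, so we can assume $u=\zeta v$. By Hartogs' theorem, $Z$ descends to a holomorphic vector field, which is tangent to the axes. Hence $Z(v)/v\in\C\{u,v\}$. In the chart $(\zeta,v)$ of the blow-up, the eigenvalues of $Z$ at the origin are $1$ and $-\alpha$, so this function takes the value $-\alpha$ at $0$. It remains to rename $v$ as $w$.
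\end{proof}

The flow of $Z$ has the form
\[
\exp(tZ)(\zeta,w)=\big(e^t\zeta,\;we^{\ell(t,\zeta,w)}\big),\qquad
\ell=\int_0^t(b-\alpha)\circ\exp(sZ)\,ds,
\]
where $\ell$ is holomorphic near $\{w=0\}\subset\C^3$. In the variables $(u,v)=(\zeta w,w)$, the linear part of $Z$ multiplies $u^iv^j$ by $i-(i+j)\alpha$. This number is not zero if $i+j>0$. So there is a unique $\Gamma\in\C[[u,v]]$ with $\Gamma(0)=0$ and $Z(\Gamma)=-b$. Set
\[
\gamma(\zeta,w)=\Gamma(\zeta w,w)\in w\,\C[\zeta][[w]].
\]
Integrating along the flow, we obtain the identity of power series in $w$
\begin{equation}\label{cohom}
\ell(t,\zeta,w)+\gamma\big(e^t\zeta,we^{\ell(t,\zeta,w)}\big)=\gamma(\zeta,w)-\alpha t.
\end{equation}
For $t=2\pi i$, it says that the formal diffeomorphism $\Lambda_\zeta(w)=we^{\gamma(\zeta,w)}$ satisfies
\begin{equation}\label{linearize}
\Lambda_\zeta\circ h_\zeta=e^{-2\pi i\alpha}\Lambda_\zeta,\qquad\zeta\in\C^*.
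\end{equation}

\section{Main construction}\label{secmain}

Fix an indefinite bundle $N$ and an irrational $\alpha\in(0,1)$. We prove Theorem \ref{realization} here, except for one proposition that is postponed.

\subsection*{The linear data}
The following choices do not depend on $h$. Let $P\subset N$ be the term of the Harder--Narasimhan filtration that collects the positive slopes, and let $Q=N/P$. Then $P\neq0$ is ample, $Q$ has no positive slope, and $Q^*$ has a subbundle $B$ of positive degree. We also write $N$ for the total space of $N$, and we denote by $E\subset N$ the total space of $P$.

Choose a meromorphic frame $y=(y_1,\dots,y_{n-r})$ of $Q^*\subset N^*$, where $r=\rk P$. Complete it with $x=(x_1,\dots,x_r)$ to a meromorphic frame of $N^*$. Outside a finite set $\Sigma\subset A$ this is a holomorphic frame. There we write the points of $N$ as $(a,x,y)$, with $a\in A$, and $E=\{y=0\}$. For $c\in\C^*$, put
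\[
c\star(a,x,y)=(a,x,cy).
\]
In other words, $c\star z=z+(c-1)\Pi z$, where $\Pi$ is a meromorphic endomorphism of $N$ that vanishes on $P$. Let $D$ be an effective divisor that bounds the poles of $\Pi$.

Take a meromorphic function $f$ on $A$ with a simple zero $p\notin\Sigma$. After multiplying $f$ by a constant, $\zeta=f$ is a coordinate on a disc $A_0=\{|\zeta|<2\}$ centered at $p$ and disjoint from $\Sigma$. Let $A_1$ be the complement in $A$ of the closed unit disc of $A_0$.

Let $D'$ be the sum of $D$ and the polar divisor of $f$. By Riemann--Roch, $S^kB(-D')$ has a nonzero section for some $k\ge1$. We regard it as a holomorphic function
\[
W=W(a,y)
\]
on $N$, homogeneous of degree $k$ in $y$. Both $W$ and $fW$ are holomorphic sections of $S^kQ^*(-D)$.

Finally, for $x$ small and $1<|\zeta|<2$, define
\begin{equation}\label{time}
\sigma(x)=e^{x_1}-1,\qquad t=t(\zeta,x)=\log\Big(1-\frac{\sigma(x)}{\zeta}\Big).
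\end{equation}
Thus $t(\zeta,0)=0$ and $e^t\zeta=\zeta-\sigma(x)$.

\subsection*{A neighborhood with the prescribed holonomy}
Given $h\in\diff_\alpha$, take $Z$, $\ell$, $\Gamma$ and $\gamma$ as in Section \ref{secsaddle}. We define $X_h$ by gluing $N|_{A_1}$ to $N|_{A_0}$, near the zero section, through the map
\[
G_h(\zeta,x,y)=\Big(\zeta,\;x,\;e^{\ell(t,\zeta,W(\zeta,y))/k}\,y\Big).
\]
Since $\ell$ vanishes for $t=0$, we have $G_h=\id+O(|x||y|)$. So $X_h$ is a neighborhood of $A$ with normal bundle $N$. It contains the germ of $E$, and $N_{E/X_h}|_A=Q$.

We denote by $X_*$ the neighborhood that corresponds to $b=0$. Its gluing map is
\[
G_*(\zeta,x,y)=\big(\zeta,x,e^{-\alpha t/k}y\big).
\]

\begin{rem}
The maps $\pi_1=(f,W)$ and $\pi_0=(\zeta-\sigma,W)$ on the two charts satisfy $\pi_0\circ G_h=\exp(tZ)\circ\pi_1$. So the gluing respects the pullbacks of the foliation defined by $Z$. For $N=\OO(1)\oplus\OO(-1)$ we can take $k=1$ and $W=y$. Then $X_h$ is a foliated threefold, and the surface $E$ is invariant, with holonomy generated by $h$.
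\end{rem}

\subsection*{The formal class}

\begin{pro}\label{formal}
There is an isomorphism $\psi\colon X_h\to X_*$, formal along $E$ and equal to the identity on $E$, which is given over $A_1$ by
\[
\psi_1(z)=e^{\gamma(f,W(z))/k}\star z.
\]
\end{pro}
\begin{proof}
We have
\[
\psi_1(z)=z+\big(e^{\Gamma(fW,W)/k}-1\big)\,\Pi z.
\]
The homogeneous components of the factor in parentheses are holomorphic sections of $S^{jk}Q^*(-D)$, $j\ge1$, so they cancel the poles of $\Pi$. Hence $\psi_1$ is formal along $E$ over the whole of $A_1$. It agrees with the identity modulo the square of the ideal of $E$, so it is invertible. Over $A_0$ we set
\[
\psi_0(z)=e^{\gamma(\zeta-\sigma(x),\,W(z))/k}\star z,
\]
which is invertible for the same reason.

The map $G_h$ multiplies $W$ by $e^\ell$, where $\ell=\ell(t,\zeta,W)$. Therefore $\psi_0\circ G_h$ fixes $(\zeta,x)$ and multiplies $y$ by the exponential of
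\[
\frac1k\Big(\ell+\gamma(e^t\zeta,We^\ell)\Big)=\frac1k\big(\gamma(\zeta,W)-\alpha t\big),
\]
where we used \eqref{cohom}. That is, $\psi_0\circ G_h=G_*\circ\psi_1$.
\end{proof}

\subsection*{Recovering the holonomy}
The map $G_*$ commutes with $\star$. So
\[
R=\sum_i y_i\,\partial_{y_i}
\]
is a meromorphic vector field on $X_*$, with poles only over $\Sigma$. The choice of $\sigma$ in \eqref{time} was made to obtain the following rigidity property.

\begin{pro}\label{rigid}
Every automorphism of $X_*$ that is formal along $E$ and sends $A$ onto $A$ preserves $R$.
\end{pro}

\subsection*{Proof of Theorem \ref{realization}}
The first assertion follows from Proposition \ref{formal}. Let $\Phi\colon X_h\to X_{\tilde h}$ be an analytic equivalence, and mark with a tilde the objects attached to $\tilde h$. By Lemma \ref{unique} we have $\Phi(E)=E$. So
\[
\Psi=\tilde\psi\circ\Phi\circ\psi^{-1}
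\]
is an automorphism of $X_*$, formal along $E$. It preserves $R$ by Proposition \ref{rigid}.

The sets $A_1$ and $\Phi^{-1}(A_1)$ intersect, because we can assume from the start that $A_0$ is small. Indeed, in positive genus two complements of closed discs always meet. In genus zero we enlarge the chart $A_1$ to $A\setminus\{p\}$. This changes neither the germs nor the formulas above, since $t$ is defined near every point of $A_0\setminus\{p\}$. We make this enlargement in every genus for the rest of this proof.

Choose $a\in A$ so that both $a$ and $\tilde a=\Phi(a)$ avoid the following finite sets: $\Sigma$, the zeros and poles of $f$, and the points over which $W$ vanishes identically. Put $\zeta_0=f(a)$ and $\zeta_1=f(\tilde a)$. Since $\Psi$ preserves $R$, near $a$ its base component and its $x$ components do not depend on $y$, and its $y$ components are linear in $y$. Thus
\[
\Psi(a,0,y)=(\tilde a,0,Ly)
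\]
for an invertible matrix $L$. Take $y_0$ such that $c=W(a,y_0)$ and $\tilde c=W(\tilde a,Ly_0)$ are not zero, and consider the holomorphic function
\[
F(s)=W\big(\Phi(a,0,sy_0)\big),\qquad s\in(\C,0).
\]
The maps $\psi$ and $\tilde\psi$ preserve the projection to $A$, so the curve $\Phi(a,0,sy_0)$ lies over $\tilde a$. Evaluating $W\circ\tilde\psi\circ\Phi=W\circ\Psi\circ\psi$ at $(a,0,sy_0)$, we get
\[
\tilde\Lambda_{\zeta_1}\big(F(s)\big)=\frac{\tilde c}{c}\,\Lambda_{\zeta_0}(cs^k).
\]
So the formal diffeomorphism $H=\tilde\Lambda_{\zeta_1}^{-1}\circ\big(\frac{\tilde c}{c}\Lambda_{\zeta_0}\big)$ satisfies $H(cs^k)=F(s)$, and therefore it converges. By \eqref{linearize}, it conjugates $h_{\zeta_0}$ to $\tilde h_{\zeta_1}$. Hence $h$ and $\tilde h$ are analytically conjugate by Proposition \ref{field}. \qed

\section{Line bundles without meromorphic sections}\label{seclines}

For $\beta\in\C$, the transition function $e^{\beta t}$ defines a line bundle on the germ of $E$ along $A$. We show that it has no nonzero meromorphic section unless $\beta$ is an integer.

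\begin{pro}\label{nosection}
Let $\beta\notin\mathbb Z$. Let $s_0$ and $s_1$ be germs of meromorphic functions on $E$ along $A_0$ and $A_1$, respectively. If $s_0=e^{\beta t}s_1$ along $A_0\cap A_1$, then $s_0=0$ and $s_1=0$.
\end{pro}
\begin{proof}
Otherwise both are nonzero. Let $\theta=\sum x_i\partial_{x_i}$ be the Euler vector field of $P$, which is holomorphic on $E$. Since $\theta(t)=-\theta(\sigma)/(\zeta-\sigma)$, the two expressions
\[
g=\frac{\theta(s_1)}{s_1},\qquad g=\frac{\theta(s_0)}{s_0}+\beta\,\frac{\theta(\sigma)}{\zeta-\sigma}
\]
define a meromorphic function on a neighborhood of $A$ in $E$.

Consider the germ at $p$ of the smooth hypersurface $C=\{\zeta=\sigma(x)\}$. Write $s_0=(\zeta-\sigma)^mu$, where $m\in\mathbb Z$ and $u$ has neither a zero nor a pole at a general point of $C$. Then
\[
g=(\beta-m)\,\frac{x_1e^{x_1}}{\zeta-\sigma}+\frac{\theta(u)}{u},
\]
so $g$ has a pole along $C$.

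The meromorphic functions $f,x_1,\dots,x_r$ are algebraically independent on $E$, and $\dim E=r+1$. By Lemma \ref{dependence} there is a relation
\[
q_d(f,x)\,g^d+\dots+q_0(f,x)=0,
\]
where $d\ge1$, the $q_i$ are polynomials and $q_d\neq0$. Dividing by $g^d$, we see that $q_d(f,x)$ vanishes on $C$. This means that $q_d(e^{x_1}-1,x)\equiv0$, which contradicts the transcendence of the exponential function.
\end{proof}

\section{Proof of Proposition \ref{rigid}}\label{secrigid}

Let $\mathcal K$ be the sheaf on $E\subset X_*$ whose sections, in local coordinates adapted to $E$, are the formal power series in the equations of $E$ with meromorphic coefficients. By Taylor's formula, it does not depend on the coordinates and is preserved by the automorphisms that are formal along $E$. The same holds for the ideal $\mathcal J\subset\mathcal K$ of series without constant term.

The functions $(x,y)$ differ from a holomorphic frame of $N^*$ by a matrix that is meromorphic on $A$. So in each of the two charts, even over $\Sigma$, a section of $\mathcal K$ has a unique expansion
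\[
\sum_\nu c_\nu(a,x)\,y^\nu
\]
with $c_\nu$ meromorphic on $E$.

\begin{lem}\label{homogeneous}
Let $F_0$ and $F_1$ be sections of $\mathcal K$ near $A_0$ and $A_1$, written in the respective charts. Suppose that $F_0\circ G_*=e^{-j\alpha t/k}F_1$ for an integer $j\ge0$. Then $F_0$ and $F_1$ are homogeneous of degree $j$ in $y$.
\end{lem}
\begin{proof}
The coefficients of $y^\nu$ satisfy $c_{0,\nu}=e^{\beta t}c_{1,\nu}$ with $\beta=(|\nu|-j)\alpha/k$. If $|\nu|\neq j$, then $\beta$ is irrational and Proposition \ref{nosection} applies.
\end{proof}

Let $\Psi$ be an automorphism as in Proposition \ref{rigid}, and put $R'=\Psi^*R$. This is a vector field with coefficients in $\mathcal K$. The derivation $R$ sends $\mathcal K$ into $\mathcal J$ and induces the identity on $\mathcal J/\mathcal J^2$, so $R'$ has the same two properties.

The functions $f,x_1,\dots,x_r$ are preserved by $G_*$, so they are global sections of $\mathcal K$. Hence $R'(f)$ and $R'(x_i)$ are global sections of $\mathcal J$. By Lemma \ref{homogeneous} with $j=0$, they vanish. In particular $R'(t)=0$.

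Now apply $R'$ to the relation $y_i\circ G_*=e^{-\alpha t/k}y_i$. We find that the expressions of $R'(y_i)$ in the two charts satisfy the hypothesis of Lemma \ref{homogeneous} with $j=1$. So $R'(y_i)$ is linear in $y$. It is also congruent to $y_i$ modulo $\mathcal J^2$, whence $R'(y_i)=y_i$. Since $(f,x,y)$ are coordinates at a general point, $R'=R$. \qed

\section{Surgery along a divisor with trivial normal bundle}\label{secsurgery}

If the smallest slope is zero, there is no room for the saddles. On $\PP$ we can still use the surgery of \cite{RR}, with a gluing map that is exponentially close to the identity. The invariant will again be a monodromy. Kossovskiy and Shafikov \cite{KS} used irregular singularities for a similar purpose in CR geometry. The notation of this section is independent of the previous ones.

\begin{pro}\label{semipositive}
Let $N=\OO(a_1)\oplus\dots\oplus\OO(a_r)\oplus\OO^{q}$ on $A=\PP$, with $r,q\ge1$ and all $a_i>0$. Then \eqref{map} is not injective.
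\end{pro}

\subsection*{The model}
Put $a=a_1$. Let $Y$ be the manifold obtained from two copies of $\C\times\C^r\times\C$ by the gluing
\[
\tilde\zeta=1/\zeta,\qquad\tilde x_i=\zeta^{-a_i}x_i,\qquad\tilde w=w+\zeta^{-a}x_1^2.
\]
It carries the complete vector field $T=\partial_{x_1}=\tilde\zeta^a\partial_{\tilde x_1}+2\tilde x_1\partial_{\tilde w}$.

\begin{lem}\label{algebraic}
Every germ of meromorphic function along a curve $\{x=0,\,w=w_0\}\subset Y$ is algebraic over $\C(\zeta,x,w)$.
\end{lem}
\begin{proof}
The formulas $\zeta=s^2$, $x=(\epsilon s,0,\dots,0)$, $w=w_0$ define a map $\iota\colon\PP\to Y$. For small $\epsilon\neq0$, its image lies in the domain of the function. The bundle $\iota^*TY$ is an extension of $\OO(4)$ by $V\oplus\bigoplus_{i\ge2}\OO(2a_i)$, where $V$ has the transition rule
\[
d\tilde x_1=s^{-2a}dx_1,\qquad d\tilde w=dw+2\epsilon s^{1-2a}dx_1.
\]
The sequence $0\to\OO\to V\to\OO(2a)\to0$ does not split, because $s^{1-2a}$ is not of the form $\lambda(s)-s^{-2a}\tilde\lambda(1/s)$ with $\lambda,\tilde\lambda$ entire. A quotient line bundle of $V$ of degree $\le0$ would split it, so $V$ is ample. Thus the graph of $\iota$ in $\PP\times Y$ has ample normal bundle. Lemma \ref{dependence} gives a polynomial relation among $s,\zeta,x,w$ and the function. We conclude by taking a nonzero coefficient with respect to $s$.
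\end{proof}

Let $X$ be the neighborhood of $\PP$ with coordinates $(\zeta,\xi,x_2,\dots,x_r,y)$, in which $\zeta,x_2,\dots,x_r$ are glued as in $Y$ and
\[
\tilde\xi=\zeta^{-a}e^{-\kappa}\xi,\qquad\tilde y=\frac{y}{1+\kappa y},\qquad\text{where }\ \kappa=\tfrac12\log(1+\zeta^{-a}\xi^2).
\]
Its normal bundle is $\bigoplus\OO(a_i)\oplus\OO$. Set $E=\{y=0\}$. The formulas
\[
x_1=e^{1/y}\xi,\qquad w=e^{2/y},
\]
and the same ones with tildes, define a local biholomorphism $\delta\colon X\setminus E\to Y$. For small $c\neq0$, it identifies the germ of $X$ along the curve
\[
A_c=\{\xi=x_2=\dots=x_r=0,\ y=c\}
\]
with one of the germs in Lemma \ref{algebraic}. A computation gives
\begin{equation}\label{flat}
\delta^*T=e^{-1/y}\partial_\xi
=e^{-1/\tilde y}\Big((\tilde\zeta^a-\tilde\xi^2)\partial_{\tilde\xi}-\tilde y^2\tilde\xi\,\partial_{\tilde y}\Big).
\end{equation}

\subsection*{Extension of the almost complex structure}
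Patch $y$ and $\tilde y$ by a partition of unity on $\PP$ into a smooth function $\eta$. The quotients $\eta/y$ and $\eta/\tilde y$ are smooth and equal to $1$ on $E$. Take a smooth $\rho\colon\mathbb R\to\mathbb R$ such that $\rho=0$ on $[-\pi,-\pi/4]$, $\rho=1$ on $[\pi/4,\pi]$ and $\rho(\vartheta+2\pi)=\rho(\vartheta)+1$. On the sector $\Omega=\{|\arg\eta|<\pi/3\}$, define
\[
F(z)=\exp\big(\rho(\arg\eta(z))\,\delta^*T\big)(z).
\]
By \eqref{flat}, on a slightly larger sector $\delta^*T$ and all its derivatives are $O(|\eta|^m)$ for every $m$. Each derivative of $\rho(\arg\eta)$ is bounded by a power of $1/|\eta|$. So, after shrinking $X$, the map $F$ is a well-defined local diffeomorphism, and $F-\id$ and all its derivatives are $O(|\eta|^m)$ for every $m$.

Let $J_0$ be the almost complex structure of $X$. Put $J=F^*J_0$ on $\Omega$ and $J=J_0$ elsewhere. Since $F$ is holomorphic where $|\arg\eta|>\pi/4$, the structure $J$ is smooth and integrable on $X\setminus E$. By the estimates above, it is smooth on $X$ and $J-J_0$ vanishes to infinite order on $E$. Its Nijenhuis tensor vanishes by continuity. So $X'=(X,J)$ is a complex manifold by the Newlander--Nirenberg theorem \cite{NN}, and it contains $A$ and $E$ as complex submanifolds.

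If $g$ is a local $J$-holomorphic function, then $\bar\partial g$, computed with $J_0$, vanishes to infinite order on $E$. So the Taylor series of $g$ along $A$ is a formal holomorphic function on $X$. This defines a morphism between the completions that is the identity to first order. Hence $X$ and $X'$ are formally equivalent.

\subsection*{Proof of Proposition \ref{semipositive}}
The multivalued map
\[
\delta'=\exp\big(\rho(\arg\eta)\,T\big)\circ\delta\colon X'\setminus E\to Y
\]
is holomorphic, since one of its branches on $\Omega$ is $\delta\circ F$. The meromorphic function $x_1\circ\delta'$ increases by $1$ after one turn around $E$.

Suppose that $\Phi\colon X\to X'$ is an analytic equivalence. Then $\Phi(E)=E$ by Lemma \ref{unique}. So $g=x_1\circ\delta'\circ\Phi$ is a multivalued meromorphic function on $X\setminus E$, with branches $g+m$ for all $m\in\mathbb Z$. Each branch is single-valued near the simply connected curve $A_c$. By Lemma \ref{algebraic}, $g$ is a root of a nonzero polynomial whose coefficients are polynomials in $(\zeta,x,w)\circ\delta$. These coefficients are single-valued on $X\setminus E$. So every $g+m$ is a root, which is absurd. This proves the case $q=1$.

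For $q>1$, consider $X\times\C^{q-1}$ and $X'\times\C^{q-1}$. A holomorphic function $g$ on $X$ is constant. Otherwise $e^g,e^{g^2},e^{g^3},\dots$ would be algebraically independent near $A_c$, against Lemma \ref{algebraic}. So an equivalence between the products would send $X\times\{0\}$ onto $X'\times\{0\}$, which we have excluded. \qed

\section{An application: the types that guarantee the formal principle}\label{secapp}

We need one positive result. For a trivial normal bundle it is due to Hirschowitz, see \cite[\S1]{Hw}. We prove the general case for lack of a reference.

\begin{pro}\label{seminegative}
If $N=\bigoplus\OO(a_i)$ on $\PP$ with all $a_i\le0$, then \eqref{map} is injective.
\end{pro}
\begin{proof}
Let $X$ be a neighborhood with normal bundle $N$, and put $d=h^0(N^*)$. We first embed $X$ in $\PP\times(\C^d,0)$. Cover $\PP$ by two discs. Along each of them $X$ is a product \cite{Siu}, so $X$ is given by a gluing map
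\[
\phi(\zeta,y)=\big(1/\zeta+O(|y|),\;B(\zeta)y+O(|y|^2)\big).
\]
The dual of the evaluation map $H^0(N^*)\otimes\OO\to N^*$ makes $N$ a subbundle of $\OO^d$. Extend the frames of $N$ on the two discs to frames of $\OO^d$. The transition matrix has the form $\left(\begin{smallmatrix}B&B'\\0&B''\end{smallmatrix}\right)$. Then the gluing map
\[
(\zeta,y,z)\mapsto\big(\phi(\zeta,y)+(0,B'(\zeta)z),\;B''(\zeta)z\big)
\]
defines a neighborhood of $\PP$ with trivial normal bundle, which contains $X=\{z=0\}$. By Kodaira's theorem \cite{Ko} and the rigidity of $\PP$, this neighborhood is $\PP\times(\C^d,0)$. If $\tau$ denotes the coordinates of $\C^d$, the differentials $d\tau_i$ span $H^0(N^*)$.

Let $\psi\colon X\to X'$ be a formal equivalence, and embed $X'$ in the same way. Since all $a_i\le0$, the maps
\[
S^jH^0(N^*)\to H^0(S^jN^*),\qquad H^0(T\PP)\otimes S^jH^0(N^*)\to H^0(T\PP\otimes S^jN^*)
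\]
are surjective. By induction on the order, the first shows that every formal function on $X$ is a series in $\tau$. Similarly, the second shows that the $\PP$ component of $\psi$ has the form $M(\tau)\cdot\zeta$ with $M\in\gl(2,\C[[\tau]])$. Thus $\psi$ is the restriction of a formal map
\[
\Theta(\zeta,\tau)=\big(M(\tau)\cdot\zeta,\;\theta(\tau)\big),\qquad\theta(0)=0.
\]

By \cite{GR}, the ideal sheaves of $X$ and $X'$ are generated by finitely many homogeneous forms $F_i$ and $F'_j$ in $\C\{\tau\}[\zeta_0,\zeta_1]$. Consider the subscheme of $\mathbb P^1_{\C[[\tau]]}$ defined by the $F_i$. Its closed points lie on $\tau=0$, and the form $F'_j\circ\Theta$ vanishes in their completed local rings. So it vanishes on the subscheme. Hence, for some $m$,
\[
\zeta_l^m\,F'_j\big(M\cdot(\zeta_0,\zeta_1),\theta\big)=\sum_iC_{ijl}\,F_i(\zeta_0,\zeta_1,\tau),\qquad l=0,1,
\]
where the $C_{ijl}$ are forms with coefficients in $\C[[\tau]]$. This is a finite system of analytic equations for $M$, $\theta$ and the coefficients of the $C_{ijl}$. By Artin's approximation theorem \cite{Art}, it has a convergent solution that agrees with the formal one modulo $(\tau)^2$. The resulting holomorphic map sends $X$ into $X'$ and has the same $1$-jet as $\psi$ along $\PP$. So it is an analytic equivalence.
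\end{proof}

\subsection*{Proof of Theorem \ref{types}}
The three conditions are sufficient by Theorem \ref{definite} and Proposition \ref{seminegative}. Suppose that none of them holds. If $\mu_1>0>\mu_n$, we apply Theorem \ref{main}. If $A=\PP$ and $\mu_1>0=\mu_n$, we apply Proposition \ref{semipositive}. In the remaining case, $A$ has positive genus and some slope is zero. We reduce it to the example of Arnold and Ueda \cite{Ar,Ue}.

Take a germ $h\in\diff_\alpha$ that is not linearizable. Let $S\to A$ be the suspension of a surjective homomorphism $\pi_1(A)\to\langle h\rangle$. Its normal bundle $L$ is unitary flat of infinite order. The formal linearization of $h$ gives a divergent formal equivalence $S\to L$ over $A$. Since
\[
H^0(TA\otimes L^{-j})=H^0(L^{-j})=0,\qquad j\ge1,
\]
it is the only formal equivalence that induces the identity on $A$ and on the normal bundle.

Choose a bundle $B$ such that $N=L\oplus B$ has the given type, and let $X$ be the total space of the pullback of $B$ to $S$. Then $X$ is formally equivalent to the total space of $N$. Suppose that they are analytically equivalent. After composing with a fiberwise linear automorphism of $N$, we can assume that the equivalence induces the identity on $A$ and on the normal bundle. Then $S\subset X\to N\to L$ is an analytic equivalence with the same two properties, a contradiction. \qed

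\end{document}
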